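\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\plat}[1]{\langle #1\rangle}
\newcommand{\cups}[1]{\lfloor #1\rfloor}

\title{Quasipositivity and bridge position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We introduce a notion of quasipositivity for plats. The main result shows that a link is quasipositive if and only if one, and then every, bridge presentation of it is a quasipositive plat. It follows from the proof that a smooth complex curve in the four-ball whose boundary has bridge number $b$ is a ribbon surface with $b$ minima. In particular, the fusion number of a quasipositive slice knot is less than its bridge number. We also show that the bridge number bounds the multiplicity of any singular point of a complex curve bounded by the link. For instance, the closure of a full twist times a quasipositive $n$-braid has bridge number $n$.
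\end{abstract}

\maketitle

\section{Introduction and Background}

Let $B_n$ be the braid group with generators $\sigma_1,\ldots,\sigma_{n-1}$, taken to be right-handed half twists. A braid is {\em quasipositive} if it is a product of conjugates of the $\sigma_i$, and an oriented link is quasipositive if it is the closure of such a braid. The interest of this class comes from complex geometry. By a {\em filling} we will mean a compact embedded symplectic surface $C\subset B^4\subset\C^2$, transverse to $S^3$, whose oriented boundary is positively transverse to the standard contact structure $\xi$. Smooth complex curves transverse to $S^3$ are examples. Rudolph \cite{Rudolph1} showed that every quasipositive link type bounds a complex curve, and Boileau and Orevkov \cite{BO} showed that the boundary of any filling is quasipositive.

One would like to recognize quasipositivity without searching through all braids which represent a link. Hedden \cite{Hedden} approached this problem through the Ozsv\'ath--Szab\'o invariant $\tau$. He proved that a fibered knot is strongly quasipositive precisely when $\tau(K)=g(K)$, and he deduced from \cite{Olga} that quasipositive knots satisfy $\tau(K)=g_4(K)$. For strong quasipositivity there is now a complete answer: Iida and Suzuki \cite{IS} show that it is equivalent to sharpness of the Bennequin inequality.

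For quasipositivity much less is known. Let $\chi_4(L)$ be the largest Euler characteristic of a smooth oriented surface in $B^4$, without closed components, bounded by $L$. Rudolph's slice-Bennequin inequality $sl\le-\chi_4$ is sharp for quasipositive links \cite{Rudolph2}. The converse is Problem 1.70 of \cite{K3}; see \cite{BZ} for recent progress. Hayden \cite{Hayden} showed that a quasipositive link has {\em some} quasipositive braid of minimal index, and Orevkov \cite{Orevkov1} asks whether all of its minimal braids are quasipositive.

We do not settle these two questions. Instead we give a criterion of a different kind, which can be read on any bridge sphere.

Let $W\in B_{2b}$ be a braid whose permutation preserves $\{1,\ldots,b\}$, drawn from bottom to top. Join the endpoint $i$ to the endpoint $2b+1-i$ by nested cups at the bottom and nested caps at the top, and orient the first $b$ strands upward. We denote the resulting {\em plat} by $\plat W$. If $W$ lies in the subgroup $B_b$ braiding the first $b$ strands, then $\plat W$ is its ordinary closure. A horizontal sphere makes $\plat W$ into a $b$-bridge presentation. Every $b$-bridge presentation of an oriented link is {\em equivalent} to one of these, meaning that an orientation preserving diffeomorphism of $S^3$ matches the oriented links and the cooriented bridge spheres.

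Call $W$ a {\em quasipositive word} if it is a product of letters of the following three kinds:
$$\sigma_i,\qquad d_i^{\pm1}=(\sigma_i\sigma_{2b-i}^{-1})^{\pm1},\qquad \ell=\sigma_{b-1}\sigma_b^2\sigma_{b-1},\qquad\qquad 1\le i<b.$$
(When $b=1$ only the empty word is allowed.) We refer to letters of the first kind as {\em bands}. The letter $d_i$ slides a crossing around the cups, and $\ell$ winds one strand around both feet of the innermost cup. Each of these is absorbed by the cups, so a word without bands gives the $b$-component unlink. Note that $\ell^{-1}$ is not allowed. In Section 2 we will prove:

\begin{theorem}\label{thm:plat}
Fix any $b$-bridge presentation of an oriented link $L$. Then $L$ is quasipositive if and only if this presentation is equivalent to $\plat W$ for a quasipositive word $W\in B_{2b}$. Any such word has exactly $b-\chi_4(L)$ bands. For a knot $K$, this number is $b-1+2\tau(K)$.
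\end{theorem}

The presentation is never stabilized, and it need not be minimal. Thus the quasipositive links of bridge number at most $b$ are the plats of one explicit finitely generated submonoid of $B_{2b}$, even though their braid indices are unbounded for $b\ge2$.

The proof applies to each filling individually. Braided surfaces give ribbon presentations in which the number of minima is at least the braid index. We find that the bridge number suffices.

\begin{theorem}\label{thm:ribbon}
Let $C$ be a filling whose boundary has bridge number $b$. Then $(B^4,C)$ is diffeomorphic to a ribbon surface with $b$ minima and $b-\chi(C)$ saddles.
\end{theorem}

Recall that the {\em fusion number} of a ribbon knot is the least number of saddles in a ribbon disk.

\begin{cor}\label{cor:fusion}
A quasipositive slice knot of bridge number $b$ has fusion number at most $b-1$.
\end{cor}

This applies in particular to Lagrangian slice knots, which are quasipositive (see \cite{BZ}). We know of no such bound for general ribbon knots.

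In another direction, the method turns singularities of complex curves into lower bounds for three-dimensional invariants. Write $(z,s+it)$ for the coordinates on $\C^2$, and $S_t\subset S^3$ for the round sphere at height $t$. A {\em height function} for a link is a function $t\circ f$, with $f$ an orientation preserving diffeomorphism of $S^3$, which is Morse on the link and whose two critical points miss the link. The {\em trunk} of a link \cite{Ozawa} is the least number $N$ such that, for some height function, every regular level meets the link in at most $N$ points. It is at most twice the bridge number. A {\em singular filling} is defined like a filling, except that it may have finitely many interior singular points near which it is a complex curve.

\begin{theorem}\label{thm:mult}
If $L$ bounds a singular filling with a point of multiplicity $m$, then $L$ has trunk at least $2m$, and hence bridge number at least $m$.
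\end{theorem}

\begin{cor}\label{cor:twist}
Let $Q\in B_n$ be quasipositive, and let $\Delta_m^2$ be the full twist on the first $m\le n$ strands. The closure of $\Delta_m^2Q$ has bridge number at least $m$. If $m=n$, its bridge number and braid index equal $n$ and its trunk equals $2n$.
\end{cor}

Equality of bridge number and braid index was proved by Krishna and Morton \cite{KM} when $Q$ is a positive braid and the closure of $\Delta_n^2Q$ is an L-space knot.

All of these results rest on the following theorem, which holds for arbitrary transverse links. It says that transversality imposes no restriction on Morse position.

\begin{theorem}\label{thm:transverse}
Let $T$ be a transverse link and $h$ a height function for $T$. Then $T$ is transversely isotopic to a link $T'$ with the following property: an orientation preserving diffeomorphism of $S^3$ takes $T$ to $T'$, and takes $h^{-1}(t)$ to $S_t$ whenever $\min_T h\le t\le\max_T h$.
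\end{theorem}

\noindent{\bf Examples:}
\begin{enumerate}
\item Let $d:B_b\to B_{2b}$ be the homomorphism with $d(\sigma_i)=d_i$. Since $u\sigma_iu^{-1}=d(u)\sigma_id(u)^{-1}$, quasipositive $b$-braids are quasipositive words without the letter $\ell$.
\item Let $b=2$. As mapping classes of the four-punctured sphere, $\ell=\sigma_2^{-2}$, and $d_1$ commutes with both $\sigma_1$ and $\ell$. The crossings of $\sigma_2^{-2}$ are positive, since its strands are oppositely oriented. We recover the known fact that quasipositive two-bridge links are positive; compare \cite{Ozbagci}.
\item The plats $\plat{\sigma_1\ell^{\,k}\sigma_1^2}$ with $b=2$ and $k\ge0$ are the positive twist knots. They have three bands, while their braid index is $k+2$.
\end{enumerate}

\noindent{\bf Remarks:} Filling by holomorphic disks is due to Bedford and Gaveau \cite{BG}, Gromov \cite{Gromov} and Eliashberg \cite{El1}. The closest precedent for our use of it is Orevkov's theorem on connected sums \cite{Orevkov2}. Following Eroshkin, he cuts a complex curve along one Levi-flat ball, which it meets in one arc. Here we use a whole sweepout by such balls. The proof of Theorem \ref{thm:transverse} adapts Giroux's study of families of characteristic foliations \cite{Giroux2} to the presence of a transverse link.

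\section{Proof of Theorems and Corollaries}

We first prove Theorem \ref{thm:transverse}. We then fill the spheres $S_t$ by holomorphic disks, and read the remaining results from the way a filling meets these disks. We refer to \cite{Geiges} for background in contact geometry.

Let $K_0=S^3\cap\{z=0\}$. It meets each $S_t$ in a {\em north pole}, where $s>0$, and a {\em south pole}. With $z=re^{i\theta_0}$, the structure $\xi$ is the kernel of $r^2d\theta_0+s\,dt-t\,ds$. Put
$$\theta=\theta_0-\int_0^s\frac{t\,ds}{1-s^2-t^2},\qquad y=\int_0^s\frac{2\,ds}{(1-s^2-t^2)^2}.$$
Then $(\theta,y,t)$ identifies $S^3\setminus K_0$ with $S^1\times\R\times(-1,1)$, preserving orientation, and
$$\xi=\ker(d\theta+y\,dt).$$
The characteristic leaves of $S_t$ are the lines $\theta=\mathrm{const}$, which we call {\em meridians}. The coordinate $y$ increases toward the north.

A point where an oriented link crosses a level sphere is {\em positive} if the link rises there, and {\em negative} if it falls.

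\bigskip
\noindent{\bf Proof of Theorem \ref{thm:transverse}:} By Gray's theorem, we may keep $T$ and $h$ fixed and deform $\xi$ through contact structures to which $T$ is positively transverse. We may also move $h$ by an isotopy supported away from $T$. All the contact structures which arise are tight, so no level $\Sigma_t=h^{-1}(t)$ has a closed characteristic leaf.

Using $h$ as the coordinate $t$, write a contact form on $S^2\times(-1,1)$ as $\alpha=\beta_t+u_t\,dt$. Fix an area form $\Omega$ on $S^2$, and direct the characteristic foliation by the field $X=X_t$ with $\iota_X\Omega=\beta_t$. The contact condition is
\begin{equation}\label{eq:contact}
n:=u\dv X-Xu+\dot\beta(X)>0.
\end{equation}
At a singular point, $u$ and $\dv X$ are nonzero and have the same sign, called the sign of the point. By a {\em node} we mean a nondegenerate singular point of index $+1$. Positive nodes are sources, and negative nodes are sinks.

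Call a level {\em standard} if its only singular points are two nodes. Every other leaf then runs from the source to the sink. Call a form $\beta$ on a level transverse to $T$ {\em divided} if there is a function $v$ with
\begin{equation}\label{eq:divided}
v\dv X-Xv>0
\end{equation}
which is positive at the positive points of $T$ and negative at the negative ones. Both conditions are open. The admissible functions $v$ form a convex set, so they can be chosen smoothly in families. Our goal is to make all levels standard. We will use two observations.

\begin{lemma}\label{lem:deform}
Let $\beta^\mu_t$, $\mu\in[0,1]$, be a deformation of $\beta_t$, and let $I$ be a compact set of heights. Suppose that $\beta^\mu_t+u_t\,dt$ is a contact form, positive on $T$, for $t\notin I$, and that $\beta_t^\mu$ is divided for $t$ near $I$. Then $\xi$ can be deformed, keeping $T$ transverse, so that its characteristic foliations are given by $\beta^1_t$.
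\end{lemma}

\begin{proof}
Use $\beta^\mu_t+(u_t+\lambda\rho(t)v^\mu_t)\,dt$, where $\rho\ge0$ is a cutoff function equal to $1$ on $I$. The new term contributes nonnegatively both to \eqref{eq:contact} and to $\alpha(\dot T)$. Over $I$ both contributions are positive, and they dominate when $\lambda$ is large. First increase $\lambda$ with $\mu=0$, and then increase $\mu$.
\end{proof}

\begin{lemma}\label{lem:criterion}
Suppose $\beta$ has no closed leaves, and $\dv X\ne0$ at its singular points. Suppose $X$ points outward along the boundary of a compact subsurface $R$. If the positive singular points and positive points of $T$ lie inside $R$, and the negative ones lie outside, then $\beta$ is divided.
\end{lemma}

\begin{proof}
Let $\phi$ be the flow of $X$. By Poincar\'e recurrence and the Poincar\'e--Bendixson theorem, every invariant probability measure is supported on singular points. Hence
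$$E_a(x)=\exp\int_0^a\dv X(\phi_{-c}\,x)\,dc$$
exceeds $1$ on all of $R$ for some large $a=A$. The positive function $v_+=\int_0^AE_a\,da$ satisfies $v_+\dv X-Xv_+=E_A-1>0$ near $R$. Symmetrically, the forward flow gives a negative solution $v_-$ of \eqref{eq:divided} near the closure of the complement. Take $v=\rho v_++(1-\rho)v_-$, where $\rho$ decreases along $X$ from $1$ to $0$ in a thin collar of $\partial R$.
\end{proof}

\noindent{\em Step 1: Preparation.} After a unitary rotation and an isotopy near the minimum of $h$, we have $\Sigma_t=S_t$ for $t$ near $-1$.

Call the saddles and the points of $T$ on a level its {\em marked points}. A {\em coincidence} is a birth-death singular point, or a segment of a leaf joining two marked points. On a level without coincidences, the positive singular points and the stable separatrices of the positive saddles form a tree. This is a standard consequence of tightness \cite{El2,Geiges}. Choose one node as root, and match each saddle with the adjacent node farther from the root. Treat the negative singular points in the same way. This gives disjoint {\em cancelling arcs} containing every singular point except the two roots.

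After a small perturbation, we can apply Giroux's elimination lemma \cite{Giroux1} along such arcs, which miss $T$. In this way we make standard each level containing a critical point of $h|_T$, and also one level $\Sigma_{t_+}$ above $T$. Nearby levels are then standard as well.

On the remaining compact intervals of heights below $t_+$, put $\xi$ in general position. Then $T$ misses the singular points, these are nondegenerate or of birth-death type, and each level has at most one coincidence. There are no homoclinic loops, since a perturbation would produce a closed leaf. So every leaf runs between two singular points.

\medskip
\noindent{\em Step 2: All but finitely many of these levels are divided.} Call a coincidence {\em retrograde} if its leaf runs from a negative marked point to a positive one. Suppose a level has none. Take the union of the positive singular points, their stable separatrices, and the backward half-leaves from the positive points of $T$. This is a compact repelling graph containing no negative singular point and no negative point of $T$. Lemma \ref{lem:criterion} applies to a neighborhood $R$ of it, so the level is divided.

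Next suppose $\Sigma_c$ has a retrograde coincidence $\gamma$. On a sphere $C^\infty$-close to $\Sigma_c$, the only possible coincidence is the continuation of $\gamma$. It occurs exactly when $\delta=0$, where $\delta$ is the signed distance, on a transversal to $\gamma$, from the leaf leaving the negative point to the leaf entering the positive point. We claim that for {\em any} foliation by such spheres, $\dot\delta>0$ at each zero of $\delta$. For two saddles this is Giroux's crossing lemma \cite{Giroux2}.

Let $\gamma_t$ be a smooth family of leaves, one on each level, and put $f=\alpha(\partial_t\gamma_t)$. Differentiating the equation $\beta_t(\gamma_t')=0$ in $t$ gives
$$Xf=f\dv X-n.$$
By \eqref{eq:contact}, $f$ can only change sign from positive to negative along a leaf. For the leaves leaving a negative marked point, $f$ is negative at the start. At a point of $T$ this is transversality, and at a saddle it holds because $f$ tends to $u$. So $f<0$ all along $\gamma$ for this family. In the same way $f>0$ all along $\gamma$ for the leaves entering the positive point. Their difference is a positive multiple of $\dot\delta$, which proves the claim.

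Thus the heights which are not divided are isolated. They form a closed set, so there are finitely many.

\medskip
\noindent{\em Step 3: The retrograde levels.} Translate $t$ so that $\Sigma_0$ is retrograde. We will make the levels near $\Sigma_0$ standard, while the other levels remain divided.

If the coincidence involves a separatrix, root the corresponding tree on a nearby level at the node on that separatrix. The separatrix is then not used by the matching. So $\Sigma_0$ also has cancelling arcs which miss $T$ and contain all but two singular points. Rescale $\alpha$ so that $\pm d\beta_0>0$ along each arc of sign $\pm$. This already holds near the ends of the arc, and in between we use a factor which is sufficiently rapidly monotone along the leaf.

Near each arc, the Reeb flow gives coordinates in which $\alpha=\beta_0\pm d\zeta$ and $\Sigma_t$ is a graph $\zeta=g_t$, with $g_0=0$ and $\dot g_t>0$. Choose a constant $0<a<\min\dot g_t$. Near the arc replace $g_t$ by
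$$(1-\kappa(t))\,at+\kappa(t)g_t,$$
and interpolate back to $g_t$ with a fixed cutoff function on $\Sigma_0$. Here $\kappa$ vanishes near $0$, is nondecreasing in $|t|$, and equals $1$ outside a small interval. The new spheres still foliate, and those which have changed are $C^\infty$-close to $\Sigma_0$. By the claim in Step 2, $\Sigma_0$ is still the only one of them with a coincidence.

We now have $\epsilon>0$ and disjoint disks $U_j$ around the arcs, missing $T$, such that
$$\alpha=\beta_0\pm a\,dt\quad\text{and}\quad\pm d\beta_0>0\qquad\text{on }U_j\times[-2\epsilon,2\epsilon].$$
Given arbitrarily thin neighborhoods $V_j\subset U_j$ of the arcs, there is a form $\beta'$ which equals $\beta_0$ outside the $V_j$, has no zeros in them, and has $\pm d\beta'>0$ there. This is the two-dimensional content of the elimination lemma. Indeed, a positive arc lies in a thin disk which $X$ enters along one boundary interval and leaves along the complementary one. By Stokes' theorem the second interval has greater $\beta_0$-length. Join the two intervals by nonsingular leaves whose holonomy expands this length, and let the transverse measure increase strictly along the leaves. Negative arcs are symmetric.

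Let $\chi(t)$ be a cutoff function equal to $1$ near $[-\epsilon,\epsilon]$ and supported in $(-2\epsilon,2\epsilon)$, and set
$$\beta^\mu_t=\beta_t+\mu\chi(t)(\beta'-\beta_0).$$
Where $\dot\chi=0$, the form $\beta_t^\mu+u_t\,dt$ satisfies \eqref{eq:contact}. We claim that $\beta^\mu_t$ is divided for $\epsilon\le|t|\le2\epsilon$, if the $V_j$ are thin enough.

By compactness, we may assume that for these heights the positive $V_j$ lie inside the subsurface $R$ of Step 2 and the negative ones lie outside. The singular points of $\beta^\mu_t$ in $V_j$ have the sign of the arc. By Lemma \ref{lem:criterion}, it remains to exclude closed leaves. A closed leaf cannot cross $\partial R$, and it must meet some $V_j$, say a positive one. Follow a leaf of $\beta_t$ backward from $V_j$. Either it stays in $U_j$, or it follows the other stable separatrix of the saddle to the next node toward the root. After leaving $U_j$ it meets no $V_k$ except possibly the one containing that node. Since the graph is a tree, a closed leaf of $\beta_t^\mu$ must lie in a single disk $U_j$. This contradicts Stokes' theorem, as $d\beta^\mu_t>0$ there.

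Apply Lemma \ref{lem:deform} with $I=\operatorname{supp}\dot\chi$. Afterward the levels with $|t|\le\epsilon$ are standard, and the other levels which changed are divided.

\medskip
\noindent{\em Step 4: The divided levels.} Every nonstandard level below $t_+$ now lies in one of finitely many intervals $[t',t'']$ of divided levels with standard ends. On such an interval, $\{v_t=0\}$ is a dividing set, so it is a single circle by Giroux's criterion for tightness \cite{Geiges}. After changing the product coordinates and rescaling $\alpha$, we may assume that $v_t$ is a fixed linear height function $v$ on $S^2$. The set $\mathcal B$ of forms satisfying \eqref{eq:divided} for this $v$ is convex.

The standard forms in $\mathcal B$ are path connected. To see this, choose for such a form a Morse Lyapunov function with two critical points, having the equator as a level set. An isotopy preserving the hemispheres carries its level sets to the latitudes, and rescaling keeps the form in $\mathcal B$. We may arrange that the resulting form, evaluated on the rotation field, is at least a positive constant times the square of the distance to the poles. This condition is convex, and it implies that the form is standard.

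Choose a path of standard forms in $\mathcal B$ which agrees with $\beta_t$ near $t'$ and $t''$. Apply Lemma \ref{lem:deform} to the linear homotopy from $\beta_t$ to this path. Now all levels with $t\le t_+$ are standard.

\medskip
\noindent{\em Step 5: Comparison with the round spheres.} After a small perturbation, $T$ misses the two arcs traced by the singular points. Away from these arcs the leaf space of each level is a circle. Choose a smoothly varying coordinate $\theta$ on these circles, agreeing with the round one for $t$ near $-1$. Then the contact structure is $\ker(d\theta+y\,dt)$ for a function $y$, which is strictly monotone along the leaves by the contact condition. So $(\theta,y,t)$ is a level preserving contact embedding into $S^3\setminus K_0$, equal to the identity for $t$ near $-1$.

Restrict this embedding to a compact family of annuli, one in each level, whose union contains $T$ in its interior. Extend it by the identity over a small round ball $\{t\le t_-\}$. The domain is now a $3$-ball. By Eliashberg's uniqueness theorem for tight structures on the ball, the embedding extends to a contactomorphism of $S^3$. Every coorientation preserving contactomorphism of the standard $S^3$ is contact isotopic to the identity \cite{El2}. So the image $T'$ is transversely isotopic to the original link. The embedding also extends to a diffeomorphism which preserves the levels $t\le t_+$, by filling in the polar disks and then the upper ball. \qed

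\bigskip
We now turn to four dimensions. We use the following theorem; see \cite{GZ1,GZ2} for detailed proofs.

\begin{theorem}[Gromov \cite{Gromov}, Eliashberg \cite{El1}]\label{thm:disks}
Let $J$ be an almost complex structure on $B^4$ which is compatible with the standard symplectic form and equals $i$ near $S^3$. There is a diffeomorphism $\Phi$ of $B^4$ which is the identity near $K_0$, preserves each $S_t$, and takes each disk $B^4\cap\{s+it=\mathrm{const}\}$ to a $J$-holomorphic disk.
\end{theorem}

Let $C$ be a filling, possibly singular, and let $h$ be a height function for its boundary. Apply Theorem \ref{thm:transverse}. The trace of a sufficiently slow transverse isotopy is a symplectic collar (see \cite{EG}). After adding this collar and rescaling, we may assume that $h=t$ on the relevant levels and that $T=\partial C$ misses $K_0$.

By a further small isotopy, keeping the heights of the critical points, we make $T$ real analytic with a generic projection to the $(\theta,t)$-cylinder. Then $T$ lies on a germ of a complex curve transverse to $S^3$. Among the planes spanned by an outward vector and $\dot T$, being symplectic is a convex condition on that vector. So an isotopy in a thin collar makes $C$ agree with this germ. None of these changes affects the diffeomorphism type of $(B^4,C)$ or the singular points.

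Choose $J$ as in Theorem \ref{thm:disks} so that $C$ is $J$-holomorphic, with $J=i$ near the singular points. Define
$$\pi=(\tilde s,\tilde t\,)=(s,t)\circ\Phi^{-1},\qquad H_t=\{\tilde t=t\},\qquad \Theta_t=C\cap H_t.$$
Thus $H_t$ is a $3$-ball bounded by $S_t$, and the level sets of $\tilde s$ in it are holomorphic disks and the two poles.

\begin{prop}\label{prop:sweep}
With this notation, the following hold.
\begin{enumerate}
\item The function $\tilde s$ increases strictly toward the north along each meridian.
\item Let $t$ be a regular value of $\tilde t$ on $C$ and on $T$, and suppose $H_t$ misses the singular points. Then $\Theta_t$ is a union of arcs. Along each arc, $\tilde s$ increases strictly from a negative point of $T$ to a positive point of $T$.
\item Suppose $C$ is nonsingular, and $T$ has $b$ minima, all at height $t_0$, and $b$ maxima, all at height $t_1$. For small $\epsilon$, each of $C\cap\{\tilde t\le t_0+\epsilon\}$ and $C\cap\{\tilde t\ge t_1-\epsilon\}$ consists of $b$ small half-disks at these points. The function $\tilde t|_C$ has finitely many critical points, all interior. At each, $\pi|_C$ is a branched cover of some degree $k\ge2$, whose local braid monodromy is conjugate to $\sigma_1\cdots\sigma_{k-1}$.
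\end{enumerate}
\end{prop}

\begin{proof}
By the Hopf lemma, the boundaries of the holomorphic disks are transverse to $\xi$, and hence to the meridians. This gives (1), the direction being determined near the poles.

The tangent planes of $C$ and of the disks are $J$-complex lines. So they either agree or meet positively. They agree precisely at the critical points of $\tilde t|_C$, and elsewhere $\pi|_C$ is an orientation preserving local diffeomorphism. Thus $\tilde s$ has no critical point on $\Theta_t$, which therefore has no closed component. Since $\pi(C)$ lies locally to the left of $\pi(T)$, positive points of $T$ are local maxima of $\tilde s|_{\Theta_t}$ and negative points are local minima. This proves (2).

For (3), put $\eta=d\tilde t\circ J$. The disks are integral surfaces of $d\tilde t=\eta=0$, so $d\eta$ lies in the ideal generated by $d\tilde t$ and $\eta$. Restricted to $C$, this says that $\tilde t|_C$ satisfies an equation $\Delta\tilde t+V\tilde t=0$ in conformal coordinates, with $V$ a smooth vector field. By the strong maximum principle, $t_0\le\tilde t\le t_1$ on $C$, with equality only at the extrema of $T$. By the Hopf lemma, $d(\tilde t|_C)\ne0$ at those points. This gives the half-disks, and it shows that there are no critical points on $\partial C$.

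Near an interior critical point, $C$ is a graph over the disk to which it is tangent. By the local description of intersections of $J$-holomorphic curves \cite{MW}, the graphing function has the form $c\zeta^k+O(|\zeta|^{k+1})$, with $c\ne0$ and $k\ge2$. Here we allow an orientation preserving linear change of the coordinates $(\tilde s,\tilde t\,)$. The remaining assertions follow.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:plat}:} For $W\in B_{2b}$, let $\cups W$ denote the tangle consisting of the nested cups followed by $W$. We have $\cups{d_i}=\cups\ell=\cups1$. The tangles $\cups r$ with $r\in B_b$ are just the braids, bent into the shape of a cup. In particular $\cups r$ determines $r$, by Artin's faithful action on the free group.

\bigskip
\noindent{\bf $\Longrightarrow$} \ Suppose $L$ is quasipositive. Take a complex curve bounded by $L$. Take also a height function as in Proposition \ref{prop:sweep}(3) which has the given bridge sphere as a middle level. We follow the tangle $\Theta_t$ from $t_0+\epsilon$ to $t_1-\epsilon$. We orient $H_t$ so that it induces the same orientation on $S_t$ as does the lower ball of $S^3$. By (3), the first of these tangles is the lower tangle of $T$, and the last is the mirror image of the upper tangle of $T$.

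Call a height {\em exceptional} if a positive point of $T$ lies south of a negative point on the same meridian. There are finitely many exceptional heights, and each involves just one pair of points. After a small smooth isotopy near the branch points, we may assume that at each critical value of $\tilde t|_C$ the $2b$ points of $T$ lie on distinct meridians.

Consider a regular height at which the points lie on distinct meridians. Slide the positive points north and the negative points south along their meridians, into small polar caps. By (1) and (2), this turns $\Theta_t$ into $b$ arcs which run monotonically through the disks from one cap to the other. Such a tangle is a braid. Now move the points, within their hemispheres, to fixed positions labeled $1,\ldots,b$ in the north and $b+1,\ldots,2b$ in the south. We call this last motion a {\em marking}. It identifies $\Theta_t$ with $\cups r$ for a unique $r\in B_b$.

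Subdivide $[t_0+\epsilon,t_1-\epsilon]$ at marked heights, so that each critical or exceptional height lies in a short interval of its own. Let $r_0,\ldots,r_N$ be the resulting braids. Over the $j$-th interval, $T$ becomes a spherical braid, which we represent by some $w_j\in B_{2b}$. The given bridge presentation is then equivalent to the plat of
$$r_0w_1\cdots w_Nr_N^{-1}=M_1\cdots M_N,\qquad M_j=r_{j-1}w_jr_j^{-1}.$$
We show that the markings and the $w_j$ can be chosen so that each $M_j$ is a quasipositive word.

\medskip
{\em An interval with no critical or exceptional height.} The sliding motion $y\mapsto y\pm\lambda$ causes no collisions at any height in the interval. So we may take $w_j$ in the subgroup $B_b\times B_b$ generated by the $\sigma_i$ with $i\neq b$. Then $M_j=d(u)u'$ for some $u,u'\in B_b$. The tangle $\Theta_t$ moves by an isotopy, so $\cups{r_{j-1}w_j}=\cups{r_j}$. Hence $\cups{u'}=\cups{M_j}=\cups1$. It follows that $u'=1$ and $M_j=d(u)$.

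\medskip
{\em A short interval around a critical value.} Use the same marking at both ends, so that $w_j=1$. The braids $r_{j-1}$ and $r_j$ are traced over two segments in the $(\tilde s,\tilde t\,)$-plane, directed by increasing $\tilde s$, which pass below and above the branch values. So $M_j=r_{j-1}r_j^{-1}$ is the monodromy of a counterclockwise loop around these values. By (3), it is a quasipositive $b$-braid. By Example (1), it is a quasipositive word.

\medskip
{\em A short interval around an exceptional height.} Let $p$ be the positive point and $q$ the negative point, so that $y_p<y_q$ when their meridians agree. Since $T$ is positively transverse to $\ker(d\theta+y\,dt)$, we have
$$\dot\theta_p>-y_p>-y_q>\dot\theta_q .$$
Thus $p$ passes $q$ counterclockwise in the $(\theta,y)$-plane. Together with the sliding motions at the two ends of the interval, this is a right-handed full twist of $p$ and $q$ along their common meridian. Choose the markings so that $p$ and $q$ have labels $b$ and $b+1$, and so that this meridian is the standard arc between them. Then $w_j=\sigma_b^2$.

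By (1), $\tilde s(p)<c<\tilde s(q)$ for some $c$. By (2), the points $p$ and $q$ therefore belong to different arcs of $\Theta_t$. After sliding, the arc of $p$ follows the common meridian, next to the boundary, everywhere north of the disk $\tilde s=c$. The arc of $q$ follows it everywhere south of that disk. So on either side of the disk only the other $b-1$ strands are braided. Near the disk the two arcs trade places by a single crossing. This crossing changes sign at the exceptional height, when their meridians pass each other. Hence
$$r_{j-1}=u\,\sigma_{b-1}^{e}\,u',\qquad r_j=u\,\sigma_{b-1}^{-e}\,u',\qquad u,u'\in B_{b-1},\quad e=\pm1.$$
The signed count of crossings between distinct arcs is an invariant of oriented tangles. We have $\cups{r_{j-1}\sigma_b^2}=\cups{r_j}$, and $\sigma_b^2$ contributes two negative crossings between distinct arcs. So $e-2=-e$, that is, $e=1$. Since $u'$ commutes with $\sigma_b$,
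$$M_j=u\,\sigma_{b-1}\sigma_b^2\sigma_{b-1}\,u^{-1}=d(u)\,\ell\,d(u)^{-1}.$$
The last equality holds because $u^{-1}d(u)$ involves only the $\sigma_i$ with $i\ge b+2$. This proves the first direction.

\bigskip
\noindent{\bf $\Longleftarrow$} \ Let $W$ be a quasipositive word with $m$ bands, and let $W_0$ be obtained by deleting them. Write $W_0$ in terms of the $\sigma_i^{\pm1}$ with $i\ne b$, together with $k$ copies of $\sigma_b^2$. The former letters have exponent sum $2k$.

We realize the unlink $\plat{W_0}$ transversely. First omit the copies of $\sigma_b^2$. What remains is a closed $b$-braid in a thin neighborhood of $K_0$. The $\sigma_i$ with $i<b$ lie on its rising half, and those with $i>b$ lie on its falling half. Its self-linking number is $2k-b$.

To insert a copy of $\sigma_b^2$, move the two strands concerned, near their poles, so that their meridians pass with $\dot\theta_p>\dot\theta_q$. Transversality requires only $y_p>-\dot\theta_p$ and $y_q<-\dot\theta_q$. So near that height we may push $p$ south and $q$ north until they have passed through each other. As above, this inserts $\sigma_b^2$ when the meridian is the standard arc. It is a single crossing change from positive to negative through transverse curves, and so it lowers the self-linking number by $2$.

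We obtain a transverse $b$-component unlink with $sl=-b$. Each component has $sl=-1$, by the Bennequin inequality. Such an unlink is transversely isotopic to the standard one \cite{BW}, so it has a filling by $b$ disks.

Now insert the bands, as in \cite{Rudolph1}. Near the site of a band, the cone on the link in $\C^2\setminus B^4$ is a union of graphs over a sector of the line $z=0$. Replace two of these graphs by a double cover with one holomorphic branch point. The result is symplectic if the strands were taken sufficiently close to $K_0$. This gives a filling of $\plat W$ with Euler characteristic $b-m$, whose boundary has $sl=m-b$. Thus $\plat W$ is quasipositive by \cite{BO}.

Finally, the slice-Bennequin inequality gives $\chi_4=b-m$. For a quasipositive knot, $\chi_4=1-2g_4=1-2\tau$ by \cite{Olga,Hedden}. \qed

\bigskip
\noindent{\bf Proof of Theorem \ref{thm:ribbon} and Corollary \ref{cor:fusion}:} Apply Proposition \ref{prop:sweep}(3) to a minimal bridge presentation. Perturb each critical point of degree $k$ into $k-1$ nondegenerate saddles. The sets $\{\tilde t\le t\}$ are $4$-balls, after rounding corners. For $t=t_0+\epsilon$, the surface in this ball is a standard system of $b$ disks bounded by an unlink.

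Between $t_0+\epsilon$ and $t_1-\epsilon$, the function $\tilde t$ has no critical points on $B^4$, $S^3$ or $T$, and it has only saddles on $C$. So the pair changes by adding a collar containing one band for each saddle. Above $t_1-\epsilon$ there remain $b$ small half-disks, each attached along a single arc. They do not change the diffeomorphism type of the pair. The number of saddles is $b-\chi(C)$, by counting Euler characteristics.

For a quasipositive slice knot, a complex curve has $\chi=\chi_4=1$, so it is a ribbon disk with $b-1$ saddles. \qed

\bigskip
\noindent{\bf Proof of Theorem \ref{thm:mult}:} Let $h$ be any height function for $L$, and apply Proposition \ref{prop:sweep}. The holomorphic disk through the given point has local intersection number at least $m$ with $C$. By positivity of intersections \cite{MW}, a generic nearby disk meets $C$ in at least $m$ distinct points. By Sard's theorem, we may take this disk to lie in a ball $H_t$ to which (2) applies. Each arc of $\Theta_t$ meets the disk at most once, so there are at least $m$ arcs. Hence $h^{-1}(t)$ meets $L$ in at least $2m$ points. \qed

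\bigskip
\noindent{\bf Proof of Corollary \ref{cor:twist}:} Take $m$ complex lines through the origin, very close to $z=0$, together with $n-m$ lines $z=\mathrm{const}$ which are disjoint from them in $B^4$. Their boundary is the closure of $\Delta_m^2\in B_n$. For each factor $u\sigma_iu^{-1}$ of $Q$, insert $uu^{-1}$ by a braid isotopy, and then insert $\sigma_i$ as in the proof of Theorem \ref{thm:plat}. This gives a singular filling of the closure of $\Delta_m^2Q$ with a point of multiplicity $m$, and Theorem \ref{thm:mult} applies. When $m=n$ we obtain
$$n\le\tfrac12\,\mathrm{trunk}\le\text{bridge number}\le\text{braid index}\le n,$$
which completes the proof. \qed

\end{document}
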